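\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sZ}{\mathbb{Z}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\sB}{\mathbb{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The supercritical contact process has subdiffusive fluctuations\\ in dimensions two and higher}
\author{Claude}
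\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the contact process on $\sZ^d$, $d\ge2$, at any supercritical infection rate, conditioned to survive. We prove that the first infection time of a site $x$ has variance at most $|x|^{1-c/\log\log|x|}$, and that the error in the shape theorem at time $s$ is at most $s^{1/2-c/\log\log s}$. Such bounds fail in dimension one. We start from the regularized points and bypasses that Dembin \cite{Dembin} used for the graph distance in percolation, and we combine them with an induction on scales based on the BK inequality. Nothing is assumed about the limit shape.
\end{abstract}

\section{Introduction}

\textbf{The contact process.}
Let $d\ge2$. Using independent Poisson processes, put recovery marks at rate $1$ on the time line of each site of $\sZ^d$, and arrows at rate $\lambda$ along each oriented nearest-neighbour edge. An infection path moves forward in time, may follow arrows, and avoids the recovery marks. For $S\subset\sZ^d$ and $s\le u$, let $\xi^S_{s,u}$ be the set of sites $y$ such that an infection path joins $S\times\{s\}$ to $(y,u)$. We write $\xi^S_u=\xi^S_{0,u}$, and $\tau^S$ is the time at which this process becomes empty. We fix $\lambda>\lambda_c$, so that $\Prb(\tau^0=\infty)>0$, and we set $\overline\Prb=\Prb(\,\cdot\mid\tau^0=\infty)$. Define
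\[t(x):=\inf\{u\ge0:x\in\xi^0_u\},\qquad H_s:=\{x:t(x)\le s\}\,.\]
The shape theorem of Durrett and Griffeath \cite{DG}, extended to all $\lambda>\lambda_c$ in \cite{BG90,Durrett}, provides a norm $\mu$ such that $t(x)/\mu(x)\to1$ as $|x|\to\infty$, $\overline\Prb$-almost surely. Here $|\cdot|$ is the $\ell_\infty$ norm. We write $\Lambda_\rho$ and $\sB(\rho)$ for the lattice balls of radius $\rho$ for $|\cdot|$ and $\mu$, and $[x]$ for a lattice point closest to $x\in\sR^d$.

\medskip
\textbf{First passage percolation.}
If recoveries are suppressed, $t(x)$ becomes a passage time in first passage percolation. For that model, Kesten \cite{Kesten} bounded the variance by $C|x|$, and Alexander \cite{Alexander} bounded the error in the shape theorem by $C\sqrt s\log s$. Benjamini, Kalai and Schramm \cite{BKS} lowered the variance bound to $C|x|/\log|x|$ for two-valued weights, and more general weights were treated in \cite{BR,DHS}. Dembin \cite{Dembin} obtained this bound for the graph distance in supercritical percolation, where weights may be infinite; see also \cite{CN}. A power saving was recently proved for rotationally invariant models by Basu, Sidoravicius and Sly \cite{BSS} and by Armstrong and Bou-Rabee \cite{AB}. The lattice version described in \cite{AB} requires an unverified curvature hypothesis.

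\medskip
\textbf{Fluctuations of the hitting times.}
In dimension one, Galves and Presutti \cite{GP} proved a central limit theorem with positive variance for the edge of the contact process. The fluctuations are therefore diffusive. For $d\ge2$ one expects them to be smaller, as in first passage percolation. Large deviation estimates were obtained by Garet and Marchand \cite{GM14}, and the increments of $t$ were controlled by Heydenreich, Hirsch and Valesin \cite{HHV}. To our knowledge, it has remained open whether the variance of $t(x)$ is $o(|x|)$. We prove that it is, with a gain larger than any power of $\log|x|$. For $c>0$, set
\[\psi_c(u):=u^{\frac12-\frac{c}{\log\log u}}\,.\]

\begin{thm}\label{thm:main}
Let $d\ge2$ and $\lambda>\lambda_c$. There exists $c_0>0$ such that the following holds with $\psi=\psi_{c_0}$.
\begin{enumerate}
\item[(i)] For $|x|$ large enough,
\[\overline{\Var}(t(x))\le\overline\E\big[(t(x)-\mu(x))^2\big]\le\psi(|x|)^2=|x|^{1-2c_0/\log\log|x|}\,.\]
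\item[(ii)] $\overline\Prb$-almost surely, for all large $s$,
\[\sB(s-\psi(s))\subset H_s\subset\sB(s+\psi(s))\,,\]
and the sets $\xi^0_s$ and $\xi^{\sZ^d}_s$ coincide in $\sB(s-\psi(s))$.
\end{enumerate}
\end{thm}

We recall the strategy of \cite{Dembin}. Closing one edge may disconnect the endpoints of a geodesic. Dembin replaces them by regularized points, following \cite{CT}, and repairs the geodesic with the local bypasses of \cite{CD}. Resampling then has a small average cost, and the averaging over translations from \cite{BKS} can be applied. We use the same idea. A point is regular if its infection lives forever, and Lemma \ref{lem:bypass} below builds bypasses from such points.

The new obstacle is that a bypass takes time. An infection that arrives late misses the arrows of the original path, so the rest of that path is lost. A bypass has a small cost only \emph{in law}. This is enough for a diffusive bound, but it does not give the control of influences required by hypercontractivity. We therefore exploit translations in a different way.

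Our key result concerns an auxiliary process whose front is Lipschitz. Fix $v\in\sR^d$ with $\mu(v)=1$, and consider the cone
\[\cK:=\sZ^d\cap\{m(w-v):m\ge0,\ \mu(w)\le1/2\}\,.\]
Let $e=[Cv]$ with $C$ a large constant. Then $z-ae\in\cK$ for every $z\in\sZ^d$ and every integer $a\ge C'|z|$. A set $A\subset\sZ^d$ is \emph{lower} if $A+\cK=A$, and $B$ is \emph{upper} if $-B$ is lower. Let $\cP_D$ be the set of pairs $(A,B)$ such that $A$ and $-B$ are lower sets containing $\cK-De$ and contained in $\cK+De$. For such a pair, set
\[\la A,B\ra:=\max\{a\in\sZ:A\cap(B+ae)\ne\emptyset\}\,.\]
Given integers $n$ and $r$, the $j$-th \emph{block} is the time interval $[(j-1)r,jr]$. We write $x\leadsto_jy$ if $y\in x-n^2e+\cK$, or if an infection path of spatial diameter at most $n^2$ crosses the $j$-th block from a site of $x+\cK$ to a site of $y-\cK$. The two occurrences of $n^2$ are only cut-offs. Define
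\[\Phi_jA:=\{y:x\leadsto_jy\text{ for some }x\in A\},\qquad\Phi_{i,k}:=\Phi_k\circ\dots\circ\Phi_{i+1}\,.\]

\begin{thm}\label{thm:cone}
There exists $c_1>0$ such that, for every large $n$, there is an integer $N\in[n^{1/25},n^{1/20}]$ with the following property. For every $v$, every $r\in[\sqrt n,n]$ and every $(A,B)\in\cP_{n^3}$, the variable $F=\la\Phi_{0,N}A,B\ra$ satisfies
\[\|F-\E F\|_{\log n}\le\sqrt{rN}\;n^{-c_1/\log\log n}\,,\]
where $\|\cdot\|_q$ is the $L^q$ norm.
\end{thm}

The mechanism is as follows. The variance over $M$ blocks is at most $M$ times the worst variance over one block. If equality nearly holds, each block contributes a function that hardly depends on the other blocks. Call the \emph{wavelength} of a block the largest sideways translation that leaves this function almost unchanged. Suppose that two blocks have the same wavelength. By the BK inequality, the infection can move sideways by that amount in the first block and come back in the second, at negligible cost. This forces most blocks in between to have a larger wavelength. There are only $O(\log n)$ dyadic wavelengths, so we reach a contradiction once $M$ is a large power of $\log n$. The existence of a sideways direction is the only use of $d\ge2$.

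Gaining a constant factor at each step of an induction on scales is the scheme of \cite{BSS,AB}, where the gain comes from rotational invariance. We select a good scale by an entropy decrement argument, as in Tao \cite{Tao}. The passage from concentration to a rate in the shape theorem adapts ideas of Alexander \cite{Alexander} and Tessera \cite{Tessera}.

\begin{rk}
We do not obtain a bound $|x|^{1-c}$. The term $\log\log|x|$ comes from the number of possible wavelengths.
\end{rk}

Section \ref{sec:background} contains the bypass lemma and the diffusive estimates. Theorems \ref{thm:main} and \ref{thm:cone} are proved in Section \ref{sec:proofs}.

\section{Background}\label{sec:background}

Constants $c,C>0$ depend only on $d$ and $\lambda$, and may change from line to line. The integer $n$ is large and $L:=\lceil\log^5n\rceil$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-c\log^3n)$.

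\subsection{Background on the contact process}

The following estimates are classical \cite{DG,BG90,Durrett}. See also \cite[Theorem I.2.30]{Liggett} and \cite[Proposition 5]{GM12}.

\begin{thm}\label{thm:est}
For all $u\ge0$, $y\in\sZ^d$ and finite $S\subset\sZ^d$,
\begin{gather*}
\Prb(H_u\not\subset\Lambda_{Cu})\le Ce^{-cu},\qquad\Prb(u<\tau^0<\infty)\le Ce^{-cu},\qquad\Prb(\tau^S<\infty)\le e^{-c\,\#S},\\
\Prb(\tau^0=\infty,\ t(y)\ge C|y|+u)\le Ce^{-cu},\\
\Prb\big(\tau^0=\infty,\ y\in\xi^{\sZ^d}_u\setminus\xi^0_u\big)\le Ce^{-cu}\quad\text{if }|y|\le cu\,.
\end{gather*}
\end{thm}

A point $(x,s)$ is \emph{regular} if $\xi^x_{s,u}\ne\emptyset$ for all $u\ge s$. Let $\widetilde0$ be the site closest to $0$ that is regular at time $0$, with a fixed rule for ties. Let $\widetilde t(y)$ be the first time at which the process started from $\widetilde0$ infects $y$, and set
\[g(y):=\E\,\widetilde t([y]),\qquad y\in\sR^d\,.\]
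Theorem \ref{thm:est} gives $\Prb(\widetilde t(y)\ge C|y|+u)\le Ce^{-cu}$. A set is \emph{thick} if it is a nonempty union of translates of $\Lambda_L$. We will use the truncated hitting times
\[T_s(S,y):=\min\big(s+n^3,\ \inf\{u\ge s:y\in\xi^S_{s,u}\}\big),\qquad T(y):=T_0(\Lambda_L,y)\,.\]
Thanks to the truncation, an inequality between such times that holds w.o.p.\ also holds in expectation, up to $o(1)$.

\begin{lem}[Bypasses]\label{lem:bypass}
There exist a constant $C_1$ and an event $\cG_0$ with $\Prb(\cG_0^c)\le e^{-cL}$ on which the following holds for all integers $0\le s\le u\le n^6$, all $S,S'\subset\Lambda_{n^6}$ and all $y\in\Lambda_{n^6}$.
\begin{enumerate}
\item[(a)] An infection path that starts at time $s$ and visits $\Lambda_{n^7}$ by time $u$ moves by at most $C(u-s+L)$ during $[s,u]$. Every translate of $\Lambda_L$ in $\Lambda_{n^7}$ contains a site that is regular at time $s$.
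\item[(b)] Let $S$ be thick, or a single site that is regular at time $s$. Suppose that each site of $S'$ is within distance $\rho$ of a site infected by $\xi^S_{s,\cdot}$ during $[s,s']$, and that $u\ge s'+C_1(\rho+L)$. Then
\[\xi^{S'}_{u,u+L}\subset\xi^S_{s,u+L}\qquad\text{and}\qquad T_s(S,y)\le T_u(S',y)\,.\]
\item[(c)] If $S$ is thick, $\xi^S_{s,\cdot}$ infects $y$ by time $s'$, and $u\ge s'+CL$, then $\xi^S_{s,u}$ meets $y+\Lambda_{CL}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cG_0$ be the event that (a) holds and that, for all $x,z\in\Lambda_{n^7}$ and all integers $0\le s\le u\le2n^6$:
\begin{itemize}
\item if an infection path of duration $L$ starts at $(x,s)$, then $(x,s)$ is regular;
\item if an infection path of duration $L$ ends at $(z,u)$, then $z\in\xi^{\sZ^d}_{s,u}$;
\item if $(x,s)$ is regular and $u-s\ge C(|z-x|+L)$, then $(x,s)$ infects $z$ by time $u$, and $z\in\xi^{\sZ^d}_{s,u}$ implies $z\in\xi^x_{s,u}$.
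\end{itemize}
Theorem \ref{thm:est}, time reversal and a union bound give $\Prb(\cG_0^c)\le e^{-cL}$.

We prove (b). Let $p\in S'$, and consider a path from $S\times\{s\}$ that comes within distance $\rho$ of $p$ at a time $s''\le s'$. If $s''\ge s+L$, its point at time $\lfloor s''\rfloor-L$ is regular. Otherwise we take a regular point of $S\times\{s\}$ within distance $2L$ of its start. In both cases, $S\times\{s\}$ infects a regular point $(x,s_1)$ such that $s_1\le s'$ is an integer and $|x-p|\le\rho+CL$.

Any site $z$ infected from $(p,u)$ during $[u,u+L]$ satisfies $|z-x|\le\rho+CL$. If $C_1$ is large, $(x,s_1)$ has thus infected $z$ by time $u$. If moreover $z\in\xi^p_{u,u+L}$, the last two properties give $z\in\xi^x_{s_1,u+L}$. This proves (b). For (c), apply (b) to $S'=y+\Lambda_L$ at time $u-L$, and use (a).
\end{proof}

Set $u_0:=\lceil3C_1L\rceil$. On $\cG_0$, for $|y|\le n^2$, part (b) gives
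\begin{equation}\label{eq:sandwich}
T(y)\le\widetilde t(y)\le T_{u_0}(\Lambda_L,y)\le C(|y|+L)\,.
\end{equation}
The same holds with $t(y)$ in place of $\widetilde t(y)$ when $\tau^0=\infty$. Since $T_{u_0}(\Lambda_L,y)$ has the law of $u_0+T(y)$, we get
\begin{equation}\label{eq:mean}
|\E\,T(y)-g(y)|\le CL\qquad(|y|\le n^2)\,.
\end{equation}

\subsection{Concentration inequalities}

We will need the martingale form of Rosenthal's inequality.

\begin{thm}[\cite{Burkholder,Hitczenko}]\label{thm:ros}
There is a universal constant $C_R\ge1$ such that, for all martingale differences $(X_j)$ and all $q\ge2$,
\[\Big\|\sum_jX_j\Big\|_q\le C_R\,q\bigg(\Big\|\Big(\sum_j\E[X_j^2\mid\cF_{j-1}]\Big)^{1/2}\Big\|_q+\Big(\sum_j\|X_j\|_q^q\Big)^{1/q}\bigg)\,.\]
\end{thm}

We will also use Cantelli's inequality in the following form: for $\epsilon<1$,
\begin{equation}\label{eq:cantelli}
\Var Z\le s^2\ \text{ and }\ \Prb(Z\ge a)\ge1-\epsilon\qquad\Longrightarrow\qquad\E Z\ge a-s\sqrt{\epsilon/(1-\epsilon)}\,.
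\end{equation}

\begin{lem}\label{lem:conc}
For $|y|\le n^2$, w.o.p.\ $|T(y)-g(y)|\le L^2\sqrt{|y|+L}$. Moreover, for all $x,y\in\sR^d$,
\begin{equation}\label{eq:subadd}
g(x+y)\le g(x)+g(y)+C\log^5(|x|+|y|+2),\qquad\mu(x)\le g(x)+C\log^5(|x|+2)\,.
\end{equation}
\end{lem}

Set $\kappa:=2d+2$. A pair $(y,u)\in\sZ^d\times\mathbb N$ is \emph{admissible} if $\Prb(t(y)\le u)\ge u^{-\kappa}$. For large $u$ this forces $|y|\le Cu$. The next lemma converts information on admissible pairs into a rate of convergence.

\begin{lem}\label{lem:rate}
Let $\psi$ be the function $\sqrt u\log^{11}u$ or one of the functions $\psi_c$. Suppose that, for each admissible pair $(y,u)$ with $u$ large, there is $\gamma\in[1,2]$ such that
\begin{equation}\label{eq:hyp}
g(\gamma y)\le\gamma u+\psi(u)\,.
\end{equation}
Then $\mu(y)\le u+2\psi(u)$ for these pairs, and $g(x)\le\mu(x)+C\psi(|x|)$ for $|x|$ large.
\end{lem}

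\begin{lem}\label{lem:diff}
We have $|g(y)-\mu(y)|\le C\sqrt{|y|+1}\log^{11}(|y|+2)$. W.o.p., for all integers $0\le s\le n^6$, all $x\in\Lambda_{n^6}$ and all $y\in\Lambda_{n^2}$,
\begin{equation}\label{eq:diff}
|T_s(x+\Lambda_L,x+y)-s-\mu(y)|\le L^3\sqrt{|y|+1}\,.
\end{equation}
\end{lem}

We denote by $\cG$ the intersection of $\cG_0$ with the event in Lemma \ref{lem:diff}. We now prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:conc}]
Let $\cF_s$ be generated by the Poisson processes up to time $s$. Take an integer $U\le C(|y|+L)$ such that $T(y)\le U$ on $\cG_0$. For an integer $s<U$, consider the increment of the martingale $\E[T(y)\mid\cF_s]$ between $s$ and $s+1$. It vanishes on $\{T(y)\le s\}$. Let $S'=\xi^{\Lambda_L}_s+\Lambda_{CL}$. On $\{T(y)>s\}\cap\cG_0$, Lemma \ref{lem:bypass} gives
\[T_{s+1}(S',y)-1\le T(y)\le T_{s+u_1}(S',y)\]
for a deterministic integer $1\le u_1\le C'L$. Given $\cF_{s+1}$, the conditional means of the two bounds are $\cF_s$-measurable and differ by $u_1$. So the increment is bounded in absolute value by
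\[u_1+Cn^3\big(\Prb(\cG_0^c\mid\cF_s)+\Prb(\cG_0^c\mid\cF_{s+1})\big)\,.\]
For $q=\log^3n$, its $L^q$ norm is at most $CL$. The remainder $T(y)-\E[T(y)\mid\cF_U]$ vanishes on $\{T(y)\le U\}$ and has $L^q$ norm $o(1)$. Theorem \ref{thm:ros} yields $\|T(y)-\E T(y)\|_q\le CqL\sqrt U$. The first claim follows from Markov's inequality and \eqref{eq:mean}.

For lattice points $x,y$, take $n=|x|+|y|+C$ and the stopping time $s=\lceil T(x)\rceil+u_0$. On $\cG_0$ we have $T(x+y)\le T_s(x+\Lambda_L,x+y)$. Taking expectations gives the first inequality in \eqref{eq:subadd}, which then extends to $\sR^d$. The shape theorem, \eqref{eq:sandwich} and the first claim show that $g(kx)/k\to\mu(x)$. Iterating $g(2x)\le2g(x)+C\log^5(|x|+2)$ gives the second inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rate}]
The bound on $\mu(y)$ follows from \eqref{eq:subadd} and \eqref{eq:hyp}.

Let $(y,u)$ be admissible with $u$ large. Put $u'=\gamma u+\psi(u)$ and $w=\lceil(u'+1)/4\rceil\in[u/4,2u/3]$. By Markov's inequality, $\widetilde t([\gamma y])\le4w$ with probability at least $1/(u'+1)$. Consider the event that, for some $0\le j\le3$ and some $p,p'\in\Lambda_{Cu}$ with $(p'-p,w)$ not admissible, the point $(p,jw)$ infects $p'$ within time $w$. Its probability is at most $Cu^{2d}w^{-\kappa}=O(u^{-2})$.

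Hence there is a realization outside this event in which $\widetilde t([\gamma y])\le4w$ and $\cG_0$ holds for $n=u$. Stop a path from $\widetilde0$ when it first reaches $[\gamma y]$, and cut it at the times $w,2w,3w$. We obtain admissible pairs $(y_j,w)$ such that
\[\frac yu=\frac14\sum_{j=1}^4\frac{y_j}w+O\Big(\frac{\psi(u)}u\Big)\,.\]
By the shape theorem, every $v$ with $\mu(v)=1$ is a limit of admissible velocities $y/u$ with $u\to\infty$. Given a large $R$, we iterate the last display until all the times lie in $[R/4,R]$. The errors are dominated by a geometric series. Thus $v$ is within $C\psi(R)/R$ of the convex hull of the admissible velocities with times in $[R/4,R]$.

Now take $v=x/\mu(x)$ and $R=\mu(x)/(2d+2)$. By Carath\'eodory's theorem,
\[x=\sum_{i=0}^da_i\frac{y_i}{w_i}+O(\psi(R)),\qquad a_i\ge0,\qquad\sum_ia_i=\mu(x)\,,\]
where the $(y_i,w_i)$ are admissible and $w_i\in[R/4,R]$. We may assume $a_0\ge2R$. Let $\gamma$ be given by \eqref{eq:hyp} for $(y_0,w_0)$, and set $x'=x-\gamma y_0$. Since $a_0\ge\gamma w_0$, we have $\mu(x')\le\mu(x)-\gamma w_0+C\psi(R)$. Together with \eqref{eq:subadd} and \eqref{eq:hyp}, this gives
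\[g(x)-\mu(x)\le g(x')-\mu(x')+C\psi(R),\qquad\mu(x')\le(1-c)\mu(x)\,.\]
We conclude by iterating.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diff}]
If $(y,u)$ is admissible, Lemma \ref{lem:conc} with $n=u$ gives $g(y)\le u+CL^2\sqrt u$. So Lemma \ref{lem:rate} applies with $\gamma=1$ and $\psi(u)=\sqrt u\log^{11}u$. With \eqref{eq:subadd}, this proves the first claim. The second follows from Lemma \ref{lem:conc} and a union bound.
\end{proof}

\section{Proofs}\label{sec:proofs}

We start with some facts on the auxiliary process. All constants are uniform in $v$ and $r$. Choose a linear form $\theta\le\mu$ with $\theta(v)=1$. The definition of $\cK$ gives
\begin{equation}\label{eq:theta}
\theta(z)\le-\mu(z)/3\qquad(z\in\cK)\,.
\end{equation}
If $A$ is lower, so is $\Phi_jA$, and
\begin{equation}\label{eq:lip}
A-n^2e\subset\Phi_jA\subset A+Cn^2e,\qquad A-ae\subset A+z\subset A+ae\quad(a\ge C|z|)\,.
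\end{equation}
Define the dual maps $\Phi_j^*B=\{x:x\leadsto_jy\text{ for some }y\in B\}$ and $\Phi^*_{i,k}=\Phi^*_{i+1}\circ\dots\circ\Phi_k^*$. Then $\Phi_{i,k}A$ meets $B$ if and only if $A$ meets $\Phi^*_{i,k}B$. Reflecting space and time exchanges the roles of $\Phi$ and $\Phi^*$.

Let $(A,B)\in\cP_D$ with $D\ge n^3$, and let $h\le n^{1/20}$. Then $|\la\Phi_{0,h}A,B\ra|\le CD$. Any chain of relations from $A$ to $B+ae$ with $|a|\le CD$ stays in $(\cK+C'De)\cap(-\cK-C'De)$. By \eqref{eq:theta}, this set has radius $O(D)$. Therefore
\begin{equation}\label{eq:local}
\la\Phi_{0,h}A,B\ra\text{ depends only on the Poisson processes in }\Lambda_{CD}\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

The following lemma transfers Theorem \ref{thm:cone} to the contact process. Its proof is postponed to the next subsection.

\begin{lem}\label{lem:transfer}
There exists $c_2>0$ such that the hypothesis of Lemma \ref{lem:rate} holds with $\psi=\psi_{c_2}$.
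\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\psi=\psi_{c_2}$. By Lemmas \ref{lem:rate} and \ref{lem:transfer}, for $|x|$ large,
\begin{equation}\label{eq:lower}
g(x)\le\mu(x)+C\psi(|x|),\qquad\Prb\big(t(x)\le\mu(x)-C\psi(|x|)\big)\le C|x|^{-\kappa}\,.
\end{equation}

To bound the upper tail, let $n=|x|$ and $k=\lceil n^{c_2/(2\log\log n)}\rceil$. Put $x_i=[ix/k]$ and $z_i=x_i-x_{i-1}$. By \eqref{eq:lower} and a union bound over $\Lambda_L$, the negative part of $T(z_i)-\mu(z_i)$ has mean at most $C\psi(n/k)$. By \eqref{eq:mean} and \eqref{eq:lower}, the same is then true of the positive part. For large $n$ we have $\psi(n/k)\le k^{-1}\sqrt{n/k}$.

Define stopping times by $s_0=u_0$ and $s_i=\lceil T_{s_{i-1}}(x_{i-1}+\Lambda_L,x_i)\rceil+u_0$. On $\cG\cap\{\tau^0=\infty\}$, repeated use of Lemma \ref{lem:bypass}(b) gives $t(x)\le s_k$. The variables
\[Z_i:=\frac{\big(T_{s_{i-1}}(x_{i-1}+\Lambda_L,x_i)-s_{i-1}-\mu(z_i)\big)_+}{CL^3\sqrt{n/k}}\]
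are independent. They are at most $1$ on $\cG$, and the sum of their means is at most $1$. By Chernoff's bound, $\sum_iZ_i\le L$ w.o.p. Hence, w.o.p.\ under $\overline\Prb$,
\[t(x)\le\mu(x)+CL^4\sqrt{n/k}+CkL\,.\]
Together with \eqref{eq:lower}, this gives
\[\overline\Prb\big(|t(x)-\mu(x)|>\psi_{c_2/5}(|x|)\big)\le C|x|^{-\kappa}\,.\]

Take $c_0=c_2/6$. Part (i) follows from this bound and the tail estimate for $t(x)$ in Theorem \ref{thm:est}. The inclusions in (ii) follow from the Borel--Cantelli lemma.

By the same lemma, almost surely $\cG_0$ holds with $n=\lceil s\rceil$ for all large $s$. Let $y\in\xi_s^{\sZ^d}\cap\sB(s-\psi_{c_0}(s))$. Then $t(y)\le s-\psi_{c_0}(s)/2$, and $(y,s)$ has an ancestor in $S'=y+\Lambda_{CL}$ at time $u=\lfloor s\rfloor-L$. Lemma \ref{lem:bypass}(b) gives $y\in\xi^0_s$.
\end{proof}

\subsection{Removing the cones}

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
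Let $(y,n)$ be admissible with $n$ large. By \eqref{eq:diff}, $\mu(y)\le n+n^{0.51}$. If $\mu(y)\le n-n^{0.51}$, then $g(y)\le n$ by Lemma \ref{lem:diff}, and $\gamma=1$ works. So we assume $|\mu(y)-n|\le n^{0.51}$. Take $v=y/\mu(y)$, take $N$ from Theorem \ref{thm:cone}, and set
\[r=\lceil(n+L^2)/N\rceil\in[n^{0.95},2n^{0.96}],\qquad\Delta=\psi_{c_1}(n)\,.\]

\emph{Step 1: the auxiliary process comes close to $y$.}
Let $F=\la\Phi_{0,N}(\Lambda_L+\cK),y-\cK\ra$. By admissibility and Lemma \ref{lem:bypass}(c), $F\ge-CL$ with probability at least $n^{-\kappa}/2$. By Theorem \ref{thm:cone} and Markov's inequality, $|F-\E F|\le C\Delta$ outside an event of probability $n^{-\kappa-1}$. Thus $\E F\ge-C\Delta$. With probability at least $1-n^{-7}$, the set $\Phi_{0,N}(\Lambda_L+\cK)$ therefore contains $y'=y-\lceil C'\Delta\rceil e$.

A chain from $\Lambda_L$ to $y'$ consists of at most $N$ infection paths and of jumps by vectors of $\cK$. On $\cG$, each path increases $\theta$ by at most $r+CL^3\sqrt r$. By \eqref{eq:theta}, the total $\mu$-length of the jumps is at most
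\[3\big(N(r+CL^3\sqrt r)+CL-\theta(y')\big)\le n^{3/5}\,.\]
In particular, the jump by $-n^2e$ is never used. We may thus work with finite cones. Define
\[S_0=\Lambda_L,\qquad A_j=S_j+\big(\cK\cap\sB(n^{3/5})\big)+\Lambda_L,\qquad S_{j+1}=\xi^{A_j}_{jr,(j+1)r}\,.\]
With probability at least $1-2n^{-7}$, we have $y'+\Lambda_L\subset A_N$.

Put $x_a=[y+av]$, and let
\[h_{-1}(a)=\E\,T(x_a),\qquad h_j(a)=\E\,T_{jr}(A_j,x_a)\quad(0\le j\le N)\,.\]
By \eqref{eq:diff},
\begin{equation}\label{eq:hN}
h_N(a)\le n+a+C\Delta\qquad(r\le a\le2r)\,.
\end{equation}

\emph{Step 2: one cone has little effect on average.}
We claim that, for $0\le j\le N$,
\begin{equation}\label{eq:onecone}
\frac1r\int_r^{2r}\big(h_{j-1}(a)-h_j(a)\big)\,da\le n^{0.34}\,.
\end{equation}
Write $s=jr$, $S=S_j$ and $b=\lceil n^{1/3}\rceil$. Let $m$ range over the powers of $11/10$ in $[1,2n^{3/5}]$, and set $S^m=S+\sB(2m/3+C)+\Lambda_L$. If $z=m'(w-v)$ with $\mu(w)\le1/2$ and $m\le m'\le1.1m$, then $\mu(z+mv)\le0.65m$. Hence $A_j\subset\bigcup_m(S^m-[mv])$. Define
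\[U_m(x)=T_s(S^m-[mv],x),\qquad W_m(x)=T_{s+\lceil m\rceil+b}(S^m,x)\,.\]

We work on $\cG$. By \eqref{eq:diff}, the process started from $S^m-[mv]$ at time $s$ infects every site of $S^m$ by time $s+m+b/2$. So does the process started from $S+\Lambda_L$ at time $s+u_0$. Lemma \ref{lem:bypass}(b) then gives
\[U_m(x)\le W_m(x),\qquad T_{s+u_0}(S+\Lambda_L,x)\le W_m(x)\,.\]
The process that defines $h_{j-1}$ equals $S$ at time $s$. By the same lemma, it hits $x$ no later than $T_{s+u_0}(S+\Lambda_L,x)$. Since $T_s(A_j,x)\ge\min_mU_m(x)$, we obtain
\begin{equation}\label{eq:sumWU}
h_{j-1}(a)-h_j(a)\le\sum_m\E[W_m(x_a)-U_m(x_a)]+o(1)\,.
\end{equation}

The set $S$ is $\cF_s$-measurable, so $W_m(x)$ has the law of $\lceil m\rceil+b+U_m(x-[mv])$. On $\cG$, moving the target by $O(1)$ changes $U_m$ by $O(L)$. Setting $\phi(a)=\E\,U_m(x_a)-a$, we find
\begin{equation}\label{eq:telescope}
\E[W_m(x_a)-U_m(x_a)]=\phi(a-m)-\phi(a)+O(b)\,.
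\end{equation}

On $\cG$, we have $S\subset\Lambda_{Cn}$ and $\theta\le s+n^{3/5}$ on $S$, by the estimate used in Step 1. Moreover $S\supset\xi_s^{\Lambda_L}$ contains a site within distance $n^{3/5}$ of $sv$, by \eqref{eq:diff} and Lemma \ref{lem:bypass}(c). These two facts and \eqref{eq:diff} give
\[|\phi(a)-n|\le Cn^{3/5}\qquad(r/2\le a\le2r)\,.\]
The average of $\phi(a-m)-\phi(a)$ over $a\in[r,2r]$ telescopes, and is at most $Cn^{3/5}m/r\le Cn^{1/4}$. There are $O(\log n)$ values of $m$. Thus \eqref{eq:sumWU} and \eqref{eq:telescope} prove \eqref{eq:onecone}.

\emph{Conclusion.}
Sum \eqref{eq:onecone} over $j$, and use \eqref{eq:hN} and \eqref{eq:mean}. There exists $a\in[r,2r]$ such that $g(y+av)\le n+a+C\Delta$. With $\gamma=1+a/\mu(y)$, we have $y+av=\gamma y$ and $|\gamma n-n-a|\le Cn^{0.47}$. The lemma follows with $c_2=c_1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}

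For a pair $\pi=(A,B)$, write
\[F_h(\pi)=\la\Phi_{0,h}A,B\ra,\qquad m_h(\pi)=\E F_h(\pi),\qquad Y_h(\pi)=F_h(\pi)-m_h(\pi)\,.\]
Let $\mathcal H(h,D,\sigma)$ be the statement that, for all $\pi\in\cP_D$,
\[\|Y_h(\pi)\|_2\le\sigma\qquad\text{and}\qquad\|Y_h(\pi)\|_q\le4C_Rq\sigma\quad(4\le q\le\log n)\,.\]

\begin{prop}\label{prop:gain}
There exist $\eta\in(0,1/2)$ and an integer $C_2$ such that the following holds for large $n$, with $M=3^Q$ and $Q=\lceil C_2\log\log n\rceil$. If $hM\le n^{1/20}$, $n^3\le D\le n^5/C_2$ and $\sigma\ge\log n$, then
\[\mathcal H(h,C_2D,\sigma)\quad\Longrightarrow\quad\mathcal H\big(hM,D,\sigma\sqrt{(1-\eta)M}\big)\,.\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We first check $\mathcal H(1,n^5,L^4\sqrt r)$. Let $(A,B)\in\cP_{n^5}$ and $a=\la A+\sB(r),B\ra$. By \eqref{eq:local}, only sites of $\Lambda_{n^6}$ matter. On $\cG$, the estimates \eqref{eq:diff} and \eqref{eq:lip} give $F_1(A,B)\le a+CL^3\sqrt r$.

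Conversely, choose $x\in A$ and $z\in\sB(r)$ with $x+z\in B+ae$. The set $A$ contains a translate of $\Lambda_L$ within distance $CL$ of $x$. By \eqref{eq:diff} and Lemma \ref{lem:bypass}(c), on $\cG$ this box has a descendant at time $r$ within distance $CL^3\sqrt r$ of $x+z$. Hence $F_1(A,B)\ge a-CL^3\sqrt r$ on $\cG$. Since $|Y_1|\le Cn^2$ always, we get $\|Y_1\|_{\log n}\le L^4\sqrt r$.

Let $N=M^J$ be the largest power of $M$ not exceeding $n^{1/20}$. Then $N\ge n^{1/25}$, $J\ge c\log n/\log\log n$ and $C_2^J\le n$. Applying Proposition \ref{prop:gain} $J$ times gives
\[\mathcal H\big(N,\,n^3,\,L^4\sqrt{rN}(1-\eta)^{J/2}\big)\,.\]
The theorem follows.
\end{proof}

\subsection{Gaining a constant factor}

It remains to prove Proposition \ref{prop:gain}. We merge $h$ consecutive blocks into one \emph{step}. From now on, the indices of $\Phi,F,m,Y$ count steps. Let $\omega_j$ denote the Poisson processes in step $j$, and let $\cF_j$ be generated by $\omega_1,\dots,\omega_j$. Every pair to which we apply $\mathcal H$ will lie in $\cP_{CD}$, for a constant $C$ independent of $C_2$. We take $C_2\ge\max(C,5)$.

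\medskip
\textbf{Duality.}
Set $F^*_l(\pi)=\la A,\Phi^*_{0,l}B\ra$ and $Y^*_l=F_l^*-m_l$. The event $\{F_l^*(\pi)\ge a\}$ is the translate by $-ae$ of the event $E_a(\pi):=\{F_l(\pi)\ge a\}$. Hence $F_l$ and $F_l^*$ have the same law, and
\begin{equation}\label{eq:dist}
\sd_l(\pi,\pi'):=\E|F_l(\pi)-F_l(\pi')|=\sum_{a\in\sZ}\Prb\big(E_a(\pi)\triangle E_a(\pi')\big)=\E|F^*_l(\pi)-F^*_l(\pi')|\,.
\end{equation}
This pseudo-distance is invariant under the commutative group $\Gamma$ of maps $(A,B)\mapsto(A+w,B+w')$ with $w-w'\in\sZ e$. We write $\pi+w=(A+w,B+w)$. If $\pi\subset\pi'$ componentwise, then $\sd_l(\pi,\pi')=m_l(\pi')-m_l(\pi)$.

Let $\Gamma_0\subset\Gamma$ be the subgroup with $w,w'\in\sZ e$. We will also use the pseudo-distance
\[\delta(\pi,\pi'):=\min_{\gamma\in\Gamma_0}\sd_1(\pi,\gamma\pi')\,.\]
Shifting $B$ by $ae$ subtracts $a$ from $F_1$, and shifting $A$ by $ae$ adds $a$ to $F_1^*$. Therefore
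\begin{equation}\label{eq:delta}
\delta(\pi,\pi')\le1+\min\big(\E|Y_1(\pi)-Y_1(\pi')|,\ \E|Y^*_1(\pi)-Y^*_1(\pi')|\big)\,.
\end{equation}

\textbf{Martingales.}
For $l\le M$, put $\alpha_j=\Phi_{0,j}A$, $\beta_j=\Phi^*_{j,l}B$ and $\pi_j=(\alpha_{j-1},\beta_j)$. The objects $\alpha_{j-1}$, $\omega_j$ and $\beta_j$ are independent. We always evaluate $Y_1(\pi_j)$ and $Y_1^*(\pi_j)$ on $\omega_j$. By duality, $\E[F_l\mid\cF_j]=\E[\la\alpha_j,\beta_j\ra\mid\cF_j]$. So the forward martingale increments of $F_l$ and the backward increments of $F^*_l$ are
\[X_j=\E[Y_1(\pi_j)\mid\cF_j],\qquad X_j^*=\E[Y^*_1(\pi_j)\mid\omega_j,\dots,\omega_l]\,.\]
The hypothesis, Jensen's inequality and Theorem \ref{thm:ros} give
\begin{equation}\label{eq:apriori}
\Var F_l\le l\sigma^2,\qquad\|Y_l\|_4\le C\sigma\sqrt l,\qquad\|Y_M\|_q\le2C_Rq\sigma\sqrt M\quad(4\le q\le\log n)\,.
\end{equation}
For the last bound we used $M^{1/4}\ge4C_R\log n$. It remains only to prove that $\Var F_M\le(1-\eta)M\sigma^2$.

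By \eqref{eq:apriori} and H\"older's inequality, there is $c_3>0$ such that
\begin{equation}\label{eq:nondeg}
\Var F_l(\pi)\ge l\sigma^2/2\qquad\Longrightarrow\qquad\E|Y_l(\pi)|\ge2c_3\sigma\sqrt l\,.
\end{equation}
Set $\ep_0=c_3/32$. The next lemma says that two close pairs share their infection paths.

\begin{lem}\label{lem:BK}
Let $l\le M$ and $s=\sigma\sqrt l$. Let $\pi=(A,B)$ and $\pi'=(A',B')$ be pairs in $\cP_{CD}$ with $\E|Y_l(\pi)|\ge c_3s$ and $\sd_l(\pi,\pi')\le2\ep_0s$. Then
\[\Prb\big(\la\Phi_{0,l}A\cap\Phi_{0,l}A',B\ra\ge m_l(\pi)-Cs\big)\ge c\,.\]
\end{lem}

\begin{proof}
Let $G=\la\Phi_{0,l}A\cap\Phi_{0,l}A',B\ra$. Write $p_a=\Prb(E_a(\pi))$ and $q_a=\Prb(E_a(\pi)\triangle E_a(\pi'))$. Suppose that $E_a(\pi)$ and $E_a(\pi')$ both occur, and choose a chain for each. If their infection paths are disjoint, the two events occur disjointly. Otherwise we can follow the chain from $A'$ up to a common point, and then continue along the chain to $B+ae$. On $\cG_0$, the spliced path respects the diameter cut-off, so that $G\ge a$.

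The BK inequality for the graphical construction \cite{BG91} bounds the probability of disjoint occurrence by the product of the probabilities. It follows that
\[\Prb(G\ge a)\ge(p_a-q_a)-p_a(p_a+q_a)-e^{-cL}\ge p_a(1-p_a)-2q_a-e^{-cL}\,.\]
If $F'$ is an independent copy of $F_l(\pi)$, then
\[\sum_ap_a(1-p_a)=\tfrac12\E|F_l(\pi)-F'|\ge c_3s/2\,.\]
By Chebyshev's inequality, the terms with $|a-m_l(\pi)|>Cs$ contribute at most $c_3s/8$. Also $2\sum_aq_a\le c_3s/8$ by \eqref{eq:dist}. Summing over the remaining values of $a$ proves the lemma.
\end{proof}

\textbf{Wavelengths.}
Fix $C_2$ large, and suppose that Proposition \ref{prop:gain} fails for every $\eta$. Then there is a sequence of counterexamples with $n\to\infty$ and $\eta\to0$. In each of them, some $(A,B)\in\cP_D$ satisfies $\Var F_M(A,B)\ge(1-\eta)M\sigma^2$. The notations $o(\cdot)$ and $o_\Prb(\cdot)$ refer to this sequence, the latter meaning convergence in probability.

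From now on $\alpha_j,\beta_j,\pi_j,X_j,X_j^*$ are those of this pair, with $l=M$. By \eqref{eq:lip}, $\pi_j\in\cP_{2D}$. Define the deficits
\[\eta_j:=2-\frac{\E X_j^2+\E (X_j^*)^2}{\sigma^2}\ge0,\qquad\text{so that}\qquad\sum_{j=1}^M\eta_j\le2\eta M\,.\]
Since $\E Y_1(\pi_j)^2\le\sigma^2$, orthogonality gives
\begin{equation}\label{eq:additive}
\|Y_1(\pi_j)-X_j\|_2\le\sigma\sqrt{\eta_j},\qquad\|Y^*_1(\pi_j)-X^*_j\|_2\le\sigma\sqrt{\eta_j}\,.
\end{equation}
Here $X_j$ does not depend on $\beta_j$, and $X_j^*$ does not depend on $\alpha_{j-1}$. Let $\pi_j'$ be an independent copy of $\pi_j$. Replacing one component at a time and using \eqref{eq:delta}, we get
\begin{equation}\label{eq:determ}
\E\,\delta(\pi_j,\pi'_j)\le4\sigma\sqrt{\eta_j}+2\,.
\end{equation}

For $w\in\sZ^d$, set
\[\rho_j(w):=\E\,\sd_1(\pi_j,\pi_j+w)\,.\]
This function is even and subadditive, and $\rho_j(w)\le C|w|$ by \eqref{eq:lip}. Invariance under $\Gamma$ gives
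\begin{equation}\label{eq:stable}
|\sd_1(\pi,\pi+w)-\sd_1(\pi',\pi'+w)|\le2\delta(\pi,\pi')\qquad\text{for all }w\,.
\end{equation}

Call step $j$ \emph{good} if $\eta_j\le\sqrt\eta$. The conditional variance of $Y_1(\pi_j)$ given $\pi_j$ is at most $\sigma^2$, and its mean is at least $(1-\eta_j)\sigma^2$. Using \eqref{eq:nondeg}, \eqref{eq:determ} and \eqref{eq:stable}, we see that for each good $j$ and each $w$, with probability $1-o(1)$,
\begin{equation}\label{eq:good}
\E\big[|Y_1(\pi_j)|\bigm|\pi_j\big]\ge2c_3\sigma,\qquad\sd_1(\pi_j,\pi_j+w)\le\rho_j(w)+\ep_0\sigma\,.
\end{equation}
If $|w|\ge CD$, then $F_1(\pi_j)$ and $F_1(\pi_j+w)$ are independent given $\pi_j$, by \eqref{eq:local}. For good $j$, it follows that
\begin{equation}\label{eq:far}
\rho_j(w)>\ep_0\sigma\qquad(|w|\ge CD)\,.
\end{equation}

Since $d\ge2$, there is a coordinate vector $z_0$ that is not parallel to $e$. It satisfies $|az_0+be|\ge c|a|$ for all $a,b$. For good $j$, define the logarithmic wavelength
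\[\ell_j:=\max\big\{\ell\ge0:\ \rho_j(2^\ell z_0+be)\le\ep_0\sigma\text{ for some }b\in\sZ\big\}\,.\]
The set is nonempty because $\sigma\to\infty$, and $\ell_j\le C\log n$ by \eqref{eq:far}. For the other steps, set $\ell_j=-1$.

\begin{lem}\label{lem:between}
Let $i<k$ be good steps such that $l:=k-i-1\to\infty$ and $\sum_{i<j<k}\eta_j=o(l)$. Suppose that $\rho_i(z+be)\le\ep_0\sigma$ and $\rho_k(z+b'e)\le\ep_0\sigma$ for some $z\in\sZ^d$ and $b,b'\in\sZ$. Then
\[\sum_{i<j<k}\ \min_{a\in\sZ}\rho_j(z+ae)=o(l\sigma)\,.\]
\end{lem}

We first show how this lemma completes the argument.

\begin{proof}[Proof of Proposition \ref{prop:gain}]
Let $\mathsf j$ be uniform in $\{1,\dots,M\}$. For $0\le a\le Q$, let $\mathcal I_a$ be the partition of this set into $3^a$ intervals of equal length. The conditional entropy of $\ell_{\mathsf j}$ given $\mathcal I_a$ is nonincreasing in $a$ and lies in $[0,2\log\log n]$. So for some $a\le Q/2$ it drops by at most $4/C_2$ between $a$ and $a+1$.

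For an interval $I$, let $\nu_I$ be the empirical law of $(\ell_j)_{j\in I}$, and let $I_1,I_2,I_3$ be its consecutive thirds. The entropy drop is the average, over $I\in\mathcal I_a$, of the mean relative entropy of $\nu_{I_1},\nu_{I_2},\nu_{I_3}$ with respect to $\nu_I$. By Markov's inequality, there is $I\in\mathcal I_a$ for which this mean is at most $12/C_2$ and $\sum_{j\in I}\eta_j\le6\eta|I|$. Note that $|I|\ge\sqrt M\to\infty$, and that all but $o(|I|)$ steps of $I$ are good. If $C_2$ is large, Pinsker's inequality shows that the three laws are within $1/10$ of each other in total variation.

The values that occur in both $I_1$ and $I_3$ therefore have $\nu_{I_2}$-mass at least $4/5$. Let $\ell$ be the largest of them. Then $\ell\ge0$, and $\ell_j\le\ell$ for at least $4/5$ of the steps of $I_2$.

Choose $i\in I_1$ and $k\in I_3$ with $\ell_i=\ell_k=\ell$, and apply Lemma \ref{lem:between} with $z=2^\ell z_0$. All but $o(|I|)$ steps $j\in I_2$ are good and satisfy $\rho_j(z+be)\le\ep_0\sigma/2$ for some $b$. By subadditivity, $\rho_j(2z+2be)\le\ep_0\sigma$, so $\ell_j>\ell$ for these steps. This is a contradiction.
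\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:between}]
Put $w=z+be$ and $w'=z+b'e$. By \eqref{eq:far}, $|w|,|w'|\le CD$. Changing all signs if necessary, we may assume $b\ge b'$.

We call $i+1,\dots,k-1$ the \emph{middle} steps. Their boundary pair is $\pi=(\alpha_i,\beta_{k-1})$. Set $s=\sigma\sqrt l$. For random pairs independent of the middle steps, we write $\pi'\approx\pi''$ if $\sd_l(\pi',\pi'')=o_\Prb(s)$.

\emph{Step 1: moving sideways at the two ends.}
Choose $p\to\infty$ with $p=o(l)$. Let $\Phi^{(1)}=\Phi_i$, and let $\Phi^{(2)},\dots,\Phi^{(p)}$ be copies of it, independent of everything else. With $\alpha=\alpha_{i-1}$, define
\[A^\circ=\bigcup_{a\le p}\big(\Phi^{(a)}\alpha\cap\Phi^{(a)}(\alpha-w)\big),\qquad A^+=\bigcup_{a\le p}\Big(\Phi^{(a)}\alpha\cup\big(\Phi^{(a)}(\alpha-w)+w\big)\Big)\,.\]
Define $B^\circ$ and $B^+$ in the same way from $\beta_k$, $w'$ and $p$ copies of $\Phi_k^*$. By \eqref{eq:lip}, these sets form pairs in $\cP_{CD}$. By construction,
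\begin{equation}\label{eq:incl}
\alpha_i,\ A^\circ,\ A^\circ+w\ \subset A^+,\qquad\beta_{k-1},\ B^\circ,\ B^\circ+w'\ \subset B^+\,.
\end{equation}
Let $\cO$ be generated by all the steps outside the middle and by all the copies.

Given $\alpha$, the set $A^+$ is a union of $2p$ sets, each with the law of $\alpha_i$. For any fixed $\beta$ with $(\alpha,\beta)\in\cP_{CD}$, the variance bound gives
\begin{equation}\label{eq:max}
\E\big[(\la A^+,\beta\ra-m_1(\alpha,\beta))_+\bigm|\alpha\big]\le\sigma\sqrt{2p}=o(s)\,.
\end{equation}
Apply this with $\beta=\Phi^*_{i,k-1}\beta_{k-1}$ and with $\beta=\Phi^*_{i,k-1}B^+$, and apply the dual statement to $B^+$. Since the pairs involved are nested, we obtain
\begin{equation}\label{eq:plus}
\pi\approx(A^+,\beta_{k-1})\approx(\alpha_i,B^+)\approx(A^+,B^+)\,.
\end{equation}

By \eqref{eq:good}, with probability $1-o(1)$ Lemma \ref{lem:BK} applies to $\pi_i$ and $\pi_i-w$ over one step. The $p$ copies are independent given $\pi_i$. Hence $\la A^\circ,\beta_i\ra\ge m_1(\pi_i)-C\sigma$ with probability $1-o(1)$. Together with \eqref{eq:max}, this shows that
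\[\la A^+,\beta_i\ra-\la A^\circ,\beta_i\ra=o_\Prb(s)\,.\]
Given $\cO$, this difference has mean $m_l(A^+,\beta_{k-1})-m_l(A^\circ,\beta_{k-1})$ and variance at most $4s^2$. By \eqref{eq:cantelli}, its conditional mean is $o_\Prb(s)$. The same argument applies at step $k$. Thus
\begin{equation}\label{eq:oneend}
(A^\circ,\beta_{k-1})\approx\pi\approx(\alpha_i,B^\circ)\,.
\end{equation}

\emph{Step 2: the two ends can be joined.}
We show that $(A^\circ,B^\circ)\approx\pi$. Choose an integer $l'=o(l)$, and set $s'=\sigma\sqrt{l'}$. We let $l'/l$ tend to $0$ so slowly that the distances in \eqref{eq:oneend} are $o_\Prb(s')$ and $\sum_{i<j<k}\eta_j=o(l')$.

Let $\beta=\beta_{i+l'}$ and $\beta^\circ=\Phi^*_{i+l',k-1}B^\circ$. In the last expression of \eqref{eq:dist}, condition on the steps after $i+l'$. This shows that the three pairs
\[(\alpha_i,\beta),\qquad(A^\circ,\beta),\qquad(\alpha_i,\beta^\circ)\]
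are within $o_\Prb(s')$ of each other for $\sd_{l'}$.

The conditional variance of $F_{l'}(\alpha_i,\beta)$ given $(\alpha_i,\beta)$ is at most $s'^2$. By Jensen's inequality, its mean is at least $\sum_{i<j\le i+l'}\E X_j^2=(1-o(1))s'^2$. So \eqref{eq:nondeg} applies to this pair with probability $1-o(1)$. By closeness, the hypotheses of Lemma \ref{lem:BK} then hold for $(\alpha_i,\beta^\circ)$ and $(A^\circ,\beta)$. That lemma and \eqref{eq:cantelli} give, with probability $1-o(1)$,
\[m_{l'}(A^\circ,\beta^\circ)-m_{l'}(\alpha_i,\beta^\circ)\ge-Cs'\,.\]
Given $\cO$, the left side has mean $m_l(A^\circ,B^\circ)-m_l(\alpha_i,B^\circ)$ and variance at most $4s^2$. By \eqref{eq:cantelli} again, this mean is at least $-o_\Prb(s)$. In view of \eqref{eq:incl}, \eqref{eq:plus} and \eqref{eq:oneend}, we conclude that
\[(A^\circ,B^\circ)\approx(A^+,B^+)\approx\pi\,.\]

\emph{Step 3: the middle is almost invariant under translation by $w$.}
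Let $\gamma\in\Gamma$ be the shift by $(w,w')$. The pair $\gamma(A^\circ,B^\circ)$ is contained in $(A^+,B^+)$, and
\[m_l\big(\gamma(A^\circ,B^\circ)\big)=m_l(A^\circ,B^\circ)+b-b'\ge m_l(A^\circ,B^\circ)\,.\]
Hence $\gamma(A^\circ,B^\circ)\approx(A^+,B^+)\approx\pi$. Since $\sd_l$ is invariant under $\gamma$, we also have $\gamma(A^\circ,B^\circ)\approx\gamma\pi$. Therefore $\gamma\pi\approx\pi$.

Let $\Theta$ translate the Poisson processes of the middle steps by $-w$. Evaluate $Y=Y_l(\pi)$ on the middle steps. Then $Y_l(\gamma\pi)=Y\circ\Theta$, so
\[\E\big[|Y-Y\circ\Theta|\bigm|\cO\big]\le2\sd_l(\pi,\gamma\pi)=o_\Prb(s)\,.\]
With the fourth moment bound in \eqref{eq:apriori}, this yields $\E(Y-Y\circ\Theta)^2=o(s^2)$.

We have $\E[Y\mid\cF_{k-1}]=\sum_{i<j<k}X_j$, and the analogous identity holds after composition with $\Theta$. The variables $X_j-X_j\circ\Theta$ are martingale differences. By orthogonality and the Cauchy--Schwarz inequality,
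\begin{equation}\label{eq:incr}
\sum_{i<j<k}\|X_j-X_j\circ\Theta\|_2=o(l\sigma)\,.
\end{equation}

\emph{Step 4: back to single steps.}
Let $\widetilde\pi_j=(\alpha_{j-1}\circ\Theta,\beta_j)$. It has the law of $\pi_j$, and $(\pi_j,\widetilde\pi_j)$ is independent of $\omega_j$. By \eqref{eq:additive}, the variable $Y_1(\widetilde\pi_j+w)$, evaluated on $\omega_j$, is within $\sigma\sqrt{\eta_j}$ of $X_j\circ\Theta$ in $L^2$. So \eqref{eq:delta} gives
\[\E\,\delta(\pi_j,\widetilde\pi_j+w)\le\|X_j-X_j\circ\Theta\|_2+2\sigma\sqrt{\eta_j}+1\,.\]
Comparing both $\pi_j$ and $\widetilde\pi_j$ with an independent copy $\pi_j'$, we also have $\E\,\delta(\widetilde\pi_j,\pi_j)\le2\E\,\delta(\pi_j,\pi_j')$. Hence \eqref{eq:determ} and \eqref{eq:incr} imply
\begin{equation}\label{eq:last}
\sum_{i<j<k}\E\,\delta(\pi_j,\pi_j+w)=o(l\sigma)\,.
\end{equation}

Finally, suppose that $\delta(\pi_j,\pi_j+w)$ is attained by shifting the two components of $\pi_j+w$ by $ae$ and $a'e$. Comparing means gives $|a-a'|\le\delta(\pi_j,\pi_j+w)$. Thus
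\[\sd_1(\pi_j,\pi_j+w+ae)\le2\delta(\pi_j,\pi_j+w)\,.\]
By \eqref{eq:stable},
\[\rho_j(w+ae)\le2\delta(\pi_j,\pi_j+w)+2\E[\delta(\pi_j,\pi_j')\mid\pi_j]\,.\]
The left side is at least the deterministic quantity $\min_{a\in\sZ}\rho_j(z+ae)$. We take expectations, sum over $j$, and conclude with \eqref{eq:determ} and \eqref{eq:last}.
\end{proof}

\end{document}
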